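\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
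\numberwithin{equation}{section}

\begin{document}

\title[Signs of intertwining operators and central $L$-values]{On the signs of intertwining operators and the non-negativity of central exterior cube $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the central value of the exterior cube $L$-function is non-negative for every cuspidal automorphic representation of $\PGL_6$ over a number field. We prove the same for the half-spin $L$-functions of $\PGSO_{12}$ and the standard $L$-function of $E_7$, for all globally generic cuspidal representations. No temperedness is assumed. The main ingredient determines the sign of the Whittaker-normalized intertwining operator, for any split group and any generic unitary inducing representation. As another application, we show that the scattering factors of the Langlands--Shahidi method have positive residues.
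\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

Let $k$ be a number field with ring of adeles $\A$, and let $H$ be a split reductive group over $k$. Let $\pi$ be a globally generic unitary cuspidal automorphic representation of $H(\A)$, and let $r$ be a symplectic representation of the dual group. The complete $L$-function $L(s,\pi,r)$ is expected to be entire, real on the real axis, and positive for $s>1$. The generalized Riemann hypothesis then predicts the following.

\begin{conj}[Non-negativity]\label{conj}
In this setting, $L(\half,\pi,r)\geq 0$.
\end{conj}

For $\PGL_2$ this goes back to the work of Waldspurger and Kohnen--Zagier (\cite{Wal81, KZ81}), and was proved in general by Guo (\cite{Guo96}). Lapid and Rallis proved it for the standard $L$-function of $\mathrm{SO}_{2n+1}$ (\cite{LR03}), and Lapid for Rankin--Selberg products of a symplectic and an orthogonal representation (\cite{Lap03}). Other cases follow from these by known functorial lifts. To our knowledge, the conjecture has remained open for the following pairs:
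\begin{equation}\label{eq three cases}
(\PGL_6,\ \wedge^3),\qquad (\PGSO_{12},\ \text{half-spin}),\qquad (E_7^{\mathrm{ad}},\ \text{standard}).
\end{equation}
Their degrees are $20$, $32$ and $56$, and no lift to a general linear group is known for them in general. The three central values are conjecturally squares of absolute values of periods, up to explicit factors (\cite{GR00, WZ21}); see \cite{PWZ21} for a relation between periods and non-vanishing. Our main result settles these cases. Throughout, the local factors are those of Shahidi (\cite{Sha90}).

\begin{thm}[Theorem \ref{thm main}]\label{thm intro}
Conjecture \ref{conj} holds for the three pairs in \eqref{eq three cases}, over every number field.
\end{thm}

For the exterior cube, we may also allow a twist.

\begin{cor}\label{cor GL6}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_6(\A)$ with central character $\omega_\pi$, and let $\chi$ be a Hecke character with $\omega_\pi\chi^2=1$. Then
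\[ L(\half,\pi,\wedge^3\otimes\chi)\geq 0. \]
\end{cor}

We start from an idea of Hazeltine, Jiang, Liu, Lo and Zhang (\cite{HJLLZ25}; see also \cite{AM25, MT11}). They read off the signature of a Hermitian family of induced representations from the signs of the normalized intertwining operator at $s=0$. Two different signs make the family non-unitary, and the unitarity of the discrete spectrum turns this into a constraint on cusp forms. We run the argument in the other direction. A residue of an Eisenstein series forces the local forms to be semi-definite, and the sign at $s=0$ tells us whether they are positive or negative. The resulting constraint is the sign of an $L$-value.

The use of residues for this purpose is due to Lapid and Rallis. The pairs in \eqref{eq three cases} come from the Heisenberg parabolic subgroups of $E_6$, $E_7$ and $E_8$, and the proof of Theorem \ref{thm intro} has two parts:
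\begin{enumerate}
\item[(i)] $L(\half,\pi,r)$ and $L(\tfrac32,\pi,r)$ cannot have opposite signs.
\item[(ii)] $L(\tfrac32,\pi,r)$ is finite and positive.
\end{enumerate}
In both parts, the difficulty is that $\pi$ is not known to be tempered. In Part (i), one has to carry the sign from $s=0$ across reducibility points. No such point is crossed in \cite{HJLLZ25}, and the local analysis in \cite{LR03, Lap03} is specific to classical groups. Our main new tool is a weighted count of signatures which does not change at reducibility points (\S\ref{sec signatures}). It works for all split groups and gives the following theorem. See \S\ref{sec pre} for the notation.

\begin{thm}[Theorem \ref{thm residues}]\label{thm residues intro}
Let $P=MN$ be a self-associate maximal parabolic subgroup of a split reductive group over $k$. Let $\pi$ be a globally generic unitary cuspidal representation of $M(\A)$ with $w\pi\cong\pi$. Then every pole of
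\[ c(s)=\prod_{i=1}^d\frac{L(1-is,\pi,r_i)}{L(1+is,\pi,r_i)} \]
on the half-line $s>0$ is simple and has positive residue.
\end{thm}

In Part (ii), the Euler product is not known to converge at $s=\frac32$. We exclude zeros and poles on $[\frac32,\infty)$ by a non-unitarity result and a mean value estimate. The idea of excluding poles through the unitarity of residues is due to Kim (\cite{Kim99}), who applied it to exceptional groups assuming a tempered unramified component (\cite{Kim08}). We need no such component.

Here is what Theorem \ref{thm residues intro} gives for the other Langlands--Shahidi $L$-functions.

\begin{cor}\label{cor tempered}
In Theorem \ref{thm residues intro}, assume that $\pi$ is tempered at all places, that $d\geq2$, and that $L(s,\pi,r_2)$ has a pole at $s=1$. Then $L(s,\pi,r_1)$ is holomorphic at $s=\half$, and
\[ L(\half,\pi,r_1)\prod_{i=2}^d\varepsilon(\half,\pi,r_i)\geq0 .\]
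\end{cor}

\begin{remark}
We do not prove Conjecture \ref{conj} for all Langlands--Shahidi $L$-functions: Corollary \ref{cor tempered} assumes temperedness and involves root numbers. When the central value vanishes, we say nothing about the sign of its derivatives.
\end{remark}

The paper is organized as follows. In \S\ref{sec pre}, we collect the known results that we use. In \S\ref{sec criterion}, we state the technical theorem on signatures and deduce the sign of the local intertwining operators. That theorem is proved in \S\ref{sec signatures}. In \S\ref{sec residues}, we prove Theorem \ref{thm residues intro} and Corollary \ref{cor tempered}. Part (ii) occupies \S\ref{sec 32}, and \S\ref{sec proof} completes the proof of the main theorem.

\section{Notation and Preliminaries}\label{sec pre}

Let $G$ be a split connected reductive group over $k$ or over a local field $F$ of characteristic zero. In the local case, we also write $G$ for $G(F)$. Fix a pinning and a non-trivial additive character. They determine a Whittaker datum for $G$ and its standard Levi subgroups, and the Tits representatives of Weyl group elements. At Archimedean places, vectors are $K$-finite and Whittaker functionals are continuous on the smooth completion. Parabolic induction is normalized. Induced representations are realized in the compact picture when the parameter varies.

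\subsection{Langlands--Shahidi $L$-functions}

Let $P=MN$ be a self-associate standard maximal parabolic subgroup, and let $\ta$ be the corresponding fundamental weight. Put $w=w_0w_0^M$, where $w_0$ and $w_0^M$ are the longest elements of the Weyl groups $W$ and $W_M$. Then $w$ preserves $M$ and its pinning, and $w\ta=-\ta$. The adjoint action of $\widehat M$ on $\widehat{\mathfrak n}$ decomposes as $r_1\oplus\cdots\oplus r_d$, where $r_i$ consists of the coroots $\beta^\vee$ with $\langle\ta,\beta^\vee\rangle=i$.

Let $\pi$ be an irreducible unitary generic representation of $M$, either local or globally generic and cuspidal, with $w\pi\cong\pi$. Put
\[ I(\pi,s)=\mathrm{Ind}_P^G\big(\pi\otimes e^{s\langle\ta,H_P(\cdot)\rangle}\big),\qquad \CL(s)=\prod_{i=1}^dL(1+is,\pi,r_i).\]
We write $\langle\cdot,\cdot\rangle$ for the invariant sesquilinear pairing of $I(\pi,-s)$ with $I(\pi,\bar s)$ defined by the inner product of $\pi$.

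We use the following facts from \cite[\S7]{Sha90}. The local $L$-factors have no zeros. Since $w\pi\cong\pi$, they are unchanged when $r_i$ is replaced by its dual, and they are real on the real axis. The complete functions $L(s,\pi,r_i)$ are meromorphic and positive for large real $s$, and
\begin{equation}\label{eq FE}
L(s,\pi,r_i)=\varepsilon(\half,\pi,r_i)\,C_i^{1/2-s}L(1-s,\pi,r_i),
\end{equation}
where $C_i>0$ and $\varepsilon(\half,\pi,r_i)=\pm1$. The local factors of tempered representations are holomorphic for $\Rea s>0$ (\cite{Sha85, HO13}).

\subsection{Normalized intertwining operators}\label{sub operators}

We work over $F$. Let $Q=M_1N_1$ be a standard parabolic subgroup, and let $\tau$ be an irreducible generic tempered representation of $M_1$. For a parabolic subgroup $Q'$ with Levi factor $M_1$ and $\nu\in\fa_{M_1,\BC}^*$, write $I_{Q'}(\tau,\nu)$ for the induced representation. Write $(\cdot,\cdot)$ for the pairing of $I_{Q'}(\tau,-\nu)$ with $I_{Q'}(\tau,\bar\nu)$.

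The Jacquet integral $\lambda_\nu$ is entire in $\nu$ and spans the space of Whittaker functionals on $I_Q(\tau,\nu)$. Put
\[\Lambda_\nu=L(1,\tau_\nu,\widehat{\mathfrak n}_1)\,\lambda_\nu .\]
Here $\tau_\nu$ is the twist of $\tau$ by $\nu$, and the $L$-factor is the product of Shahidi's factors over the reduced roots in $N_1$. Let
\[R_{Q''|Q'}(\nu):I_{Q'}(\tau,\nu)\to I_{Q''}(\tau,\nu)\]
be the intertwining operators normalized by these $L$-factors and the corresponding $\varepsilon$-factors. They are meromorphic in $\nu$ and have the following properties (\cite[Theorems 3.5, 7.9]{Sha90}, \cite[Theorem 2.1]{Art89}, \cite{Sha85, HO13}).
\begin{enumerate}
\item[(R1)] They are transitive, compatible with induction in stages, and compatible with conjugation by the Weyl group. We have $R_{Q''|Q'}(\nu)^*=R_{Q'|Q''}(-\bar\nu)$. They are holomorphic and unitary at imaginary $\nu$.
\item[(R2)] $R_{Q''|Q'}$ is holomorphic at $\nu$ if $\Rea\nu$ lies in the closed chamber of $Q'$. If $\Rea\nu$ is strictly positive on the coroots which belong to $Q'$ but not to $Q''$, then $R_{Q''|Q'}(\nu)$ is a non-zero multiple of the convergent intertwining integral.
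\item[(R3)] Let $y\in W(M_1)=N_G(M_1)/M_1$ satisfy $y\tau\cong\tau$. Translation by $y$, followed by a suitable unitary isomorphism $y\tau\to\tau$, gives unitary maps $\iota_y:I_{y^{-1}Q'}(\tau,\nu)\to I_{Q'}(\tau,y\nu)$ such that
\[R(y,\nu):=\iota_y\circ R_{y^{-1}Q|Q}(\nu)\quad\text{satisfies}\quad \Lambda_{y\nu}\circ R(y,\nu)=\Lambda_\nu .\]
\end{enumerate}
Property (R3) restates the formula for the local coefficient as a product of $\gamma$-factors. Since $I_Q(\tau,\nu)$ is irreducible for general $\nu$, it characterizes $R(y,\nu)$. Hence
\begin{equation}\label{eq cocycle}
R(y'y,\nu)=R(y',y\nu)R(y,\nu),\qquad R(y,\nu)^*=R(y^{-1},-y\bar\nu).
\end{equation}

Now let $\pi$ be a unitary generic representation of $M(F)$ with $w\pi\cong\pi$. By the standard module theorem (\cite{Vog78, HM07, HO13}),
\begin{equation}\label{eq standard}
\pi=I^M_{Q\cap M}(\tau,\nu_M)
\end{equation}
with $\tau$ generic and tempered, and $\nu_M$ real and strictly dominant for $Q\cap M$. The uniqueness of Langlands data gives $wM_1=M_1$, $w\tau\cong\tau$ and $w\nu_M=\nu_M$. We have $I(\pi,s)=I_Q(\tau,\nu_M+s\ta)$, and we put
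\[R(\pi,s):=R(w,\nu_M+s\ta):I(\pi,s)\to I(\pi,-s).\]
Write $\lambda_s$ for the Jacquet integral on $I(\pi,s)$. The $L$-factors of $\pi$ are defined through \eqref{eq standard}, so (R3) becomes
\begin{equation}\label{eq Whittaker normalization}
\CL(-s)\,\lambda_{-s}\circ R(\pi,s)=\CL(s)\,\lambda_s .
\end{equation}
This identity characterizes $R(\pi,s)$. For unramified data, the Casselman--Shalika formula gives $\lambda_s(f^0)=\CL(s)^{-1}$ for the normalized spherical vector $f^0$ (\cite{CS80}). Thus $R(\pi,s)f^0=f^0$.

\subsection{Eisenstein series}\label{sub Eisenstein}

Let $\pi$ be globally generic and cuspidal, with $w\pi\cong\pi$. We do not need multiplicity one for $M$. In the $\pi$-isotypic space of cusp forms, take the orthogonal complement of the forms whose Whittaker functions vanish. By the uniqueness of Whittaker models, this is a single copy of $\pi$. It is preserved by $w$, and we realize $\pi$ on it.

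Let $E(f,s)$ be the Eisenstein series and $M(s):I(\pi,s)\to I(\pi,-s)$ the global intertwining operator, so that $E(f,s)=E(M(s)f,-s)$. Let $S$ be a finite set of places, containing the Archimedean ones, outside which all data are unramified. The following facts are standard. See \cite[IV.2, IV.3, V.3.16]{MW95} for (E1) and (E2), and \cite[Chapters 6, 7]{Sha10} for (E3).
\begin{enumerate}
\item[(E1)] In $\Rea s>0$, the poles of $E(\cdot,s)$ and $M(s)$ coincide, and they are real and simple. At a pole $s_0$, the residues of $E$ are square integrable modulo the center, and $\langle\Res_{s_0}M(s)f,f\rangle$ is a positive constant times $\|\Res_{s_0}E(f,s)\|^2$.
\item[(E2)] On a fixed finite set of $K$-types, $M(s)$ is bounded in every region $0<\Rea s\leq b$, $|\Ima s|\geq1$. This follows from the Maass--Selberg relation.
\item[(E3)] Let $f=\otimes f_v$ with $f_v=f_v^0$ for $v\notin S$. The Whittaker coefficient of $E(f,s)$ is
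\[W(f,s)=\CL^S(s)^{-1}\prod_{v\in S}\lambda_{v,s}(f_v).\]
Moreover, if $A_v(s)$ denotes the local intertwining integral, then
\[M(s)f=\prod_{i=1}^d\frac{L^S(is,\pi,r_i)}{L^S(1+is,\pi,r_i)}\ \bigotimes_{v\in S}A_v(s)f_v\otimes\bigotimes_{v\notin S}f_v^0 .\]
\end{enumerate}

For general $s$, the operator $M(s)$ is a scalar multiple of $\otimes_vR(\pi_v,s)$. Comparing $W(f,s)=W(M(s)f,-s)$ with \eqref{eq Whittaker normalization} identifies the scalar:
\begin{equation}\label{eq factorization}
M(s)=c(s)\bigotimes_vR(\pi_v,s),\qquad c(s)=\frac{\CL(-s)}{\CL(s)} .
\end{equation}

\subsection{Heisenberg parabolic subgroups}\label{sub Heisenberg}

Suppose that $G$ has connected center and root system $E_6$, $E_7$ or $E_8$. Let $\theta$ be the highest root, and normalize the inner product by $(\theta,\theta)=2$. The Heisenberg parabolic $P=MN$ is the one for which the roots of $M$ are those orthogonal to $\theta$. In this case,
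\[\ta=\theta,\qquad w=s_\theta,\qquad d=2 .\]
The cocharacter $\theta^\vee$ is central in $M$, and $L(s,\pi,r_2)$ is the Hecke $L$-function of $\omega_\pi\circ\theta^\vee$. We write $r=r_1$ and assume that
\begin{equation}\label{eq central}
\omega_\pi\circ\theta^\vee=1 .
\end{equation}
The element $w$ acts on $M$ by $m\mapsto m\,\theta^\vee(\theta(m))^{-1}$, as one checks on the maximal torus and on root subgroups. So \eqref{eq central} implies $w\pi\cong\pi$. With $\xi$ the complete zeta function of $k$, we have
\begin{equation}\label{eq c Heisenberg}
c(s)=\frac{L(1-s,\pi,r)\,\xi(1-2s)}{L(1+s,\pi,r)\,\xi(1+2s)} .
\end{equation}

\section{A criterion on positivity and intertwining operators}\label{sec criterion}

In this section, $G$ is defined over a local field $F$. We first state the technical result behind Part (i).

\subsection{Deformation of Hermitian forms}

A \emph{standard module} is a representation $I_{P'}(\tau',\nu)$ with $\tau'$ irreducible and tempered, and $\nu$ real and in the open chamber of $P'$. Its Langlands quotient occurs in it with multiplicity one. The radical of any non-zero invariant Hermitian form on it is the maximal proper submodule.

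\begin{thm}\label{thm deformation}
Let $Y_1=I_{P'}(\tau',\nu)$ be a generic standard module, and put $Y_z=I_{P'}(\tau',z\nu)$. For $0\leq z\leq1$, let $B_z$ be an invariant Hermitian form on $Y_z$, depending analytically on $z$. Assume that
\begin{enumerate}
\item[(a)] $B_z\neq0$ for $0<z\leq1$;
\item[(b)] $B_0$ is non-degenerate, and is positive definite on the unique generic irreducible summand of $Y_0$.
\end{enumerate}
Then $B_1(f,f)>0$ for some $f\in Y_1$.
\end{thm}

We postpone the proof to \S\ref{sec signatures} and first draw the consequences that we need.

\subsection{The sign of the normalized operator}

Keep the notation of \S\ref{sub operators}. The parameter that concerns us need not be dominant, and the operator may have a pole there. We handle this by passing to the dominant chamber, as in Zhang's argument (\cite{Zha97}).

\begin{prop}\label{prop sign}
Let $y\in W(M_1)$ satisfy $y\tau\cong\tau$. Assume that $\fb=\{\nu\in\fa_{M_1}^*\mid y\nu=-\nu\}$ contains a regular element, and let $\nu_0\in\fb$. Then there is a holomorphic family $f_\nu\in I_Q(\tau,\nu)$ near $\nu_0$ such that the function
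\[\nu\mapsto(R(y,\nu)f_\nu,f_{\bar\nu}),\qquad \nu\in\fb_\BC,\]
is holomorphic near $\nu_0$ and positive at $\nu_0$.
\end{prop}

\begin{proof}
Since $y^2$ fixes a regular element, $y^2=1$. By \eqref{eq cocycle}, the form $(R(y,\nu)\cdot,\cdot)$ is Hermitian at each $\nu\in\fb$ where it is defined.

Choose a parabolic subgroup $Q^+$ with Levi factor $M_1$ whose open chamber meets $\fb$ and whose closed chamber contains $\nu_0$. Then $y^{-1}Q^+$ is the opposite parabolic $\overline{Q^+}$. Put $T_\nu=R_{Q|Q^+}(\nu)$. By (R1), for $\nu\in\fb_\BC$ we have
\begin{equation}\label{eq pullback}
B^\nu(f,f'):=(R(y,\nu)T_\nu f,T_{\bar\nu}f')=(\iota_yR_{\overline{Q^+}|Q^+}(\nu)f,f').
\end{equation}
By (R2), both $T_\nu$ and $B^\nu$ are holomorphic at $z\nu_0$ for every $z\geq0$. It suffices to find $f$ with $B^{\nu_0}(f,f)>0$, for then we can take $f_\nu=T_\nu f$.

Let $P'=M'N'\supseteq Q^+$ be the parabolic subgroup whose open chamber contains $\nu_0$. The representation of $M'$ induced from $\tau$ is a direct sum of irreducible tempered representations. For exactly one summand $\tau'$, the family $Y_z=I_{P'}(\tau',z\nu_0)$ is generic. Let $B_z$ be the restriction of $B^{z\nu_0}$ to $Y_z$. We check the hypotheses of Theorem \ref{thm deformation}.

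Let $z>0$. By (R1) and (R2), $R_{\overline{Q^+}|Q^+}(z\nu_0)$ is the composite of an isomorphism induced from $M'$ and a non-zero multiple of the Langlands intertwining integral for $P'$. So it is non-zero on $Y_z$. For general $z$ it is bijective, and then $Y_z$ is irreducible. For such $z$, the operator $\iota_yR_{\overline{Q^+}|Q^+}(z\nu_0)$ maps $Y_z$ into $I_{P'}(\tau',-z\nu_0)$, because this is the only generic summand of the target. The same holds for all $z\geq0$ by continuity. This summand pairs non-degenerately with $Y_z$. Hence $B_z\neq0$ for $z>0$, which is (a).

At $z=0$ the operator is unitary, so $B_0$ is non-degenerate. The functional $\Lambda_0$ is finite and non-zero, and it is supported on the generic irreducible summand of $I_Q(\tau,0)$. By (R3), $R(y,0)$ is the identity on that summand. Since $T_0$ is a unitary isomorphism, \eqref{eq pullback} gives (b).
\end{proof}

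\begin{cor}\label{cor local sign}
Let $\pi$ be an irreducible unitary generic representation of $M(F)$ with $w\pi\cong\pi$, and let $s_0\in\R$. There is a holomorphic family $f_s\in I(\pi,s)$ near $s_0$ such that $\langle R(\pi,s)f_s,f_{\bar s}\rangle$ is holomorphic near $s_0$ and positive at $s_0$.
\end{cor}

\begin{proof}
Write $\pi$ as in \eqref{eq standard}. Since $\pi$ is Hermitian, there is $u\in N_M(M_1)/M_1$ with $u\tau\cong\tau$ and $u\nu_M=-\nu_M$. The operator $R^M(u,\nu)$ for the group $M$ is holomorphic at $\nu_M$ by (R2). The invariant form $(R^M(u,\nu_M)\cdot,\cdot)$ on $\pi$ is a multiple of the inner product. By Proposition \ref{prop sign} for $M$, it is a positive multiple.

The operator induced from $R^M(u,\nu_M)$ is $R(u,\nu_M-s\ta)$. Put $y=uw$. By \eqref{eq cocycle}, there is a constant $C>0$ such that
\begin{align*}
\langle R(\pi,s)f,f'\rangle&=C\,(R(u,\nu_M-s\ta)R(w,\nu_M+s\ta)f,f')\\
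&=C\,(R(y,\nu_M+s\ta)f,f').
\end{align*}
The element $y$ negates both $\nu_M$ and $\ta$, and $\nu_M+s\ta$ is regular for large $s$. Now apply Proposition \ref{prop sign} at $\nu_0=\nu_M+s_0\ta$.
\end{proof}

\section{Signatures of standard modules}\label{sec signatures}

In this section, we prove Theorem \ref{thm deformation}. For Archimedean $F$, lowest $K$-types suffice. For $p$-adic $F$, we build a substitute out of several compact open subgroups.

\subsection{The Archimedean case}

Realize $\tau'$ as a summand of a representation induced from a relative discrete series $\delta$. We use Vogan's theorem (\cite[Theorem 1.1]{Vog79}, \cite[Theorem 6.6.15]{Vog81}). The lowest $K$-types of the family induced from $\delta$ occur with multiplicity one. At a weakly dominant parameter, the Langlands quotients are exactly the constituents which contain one of them.

In particular, the generic summand of $Y_0$ contains such a $K$-type $\kappa$, and $\kappa$ occurs in the Langlands quotient of $Y_z$ for every $z>0$. The form $B_z$ on $\kappa$ is given by a continuous real scalar. By (a) and (b), this scalar never vanishes and is positive at $z=0$. So it is positive at $z=1$.

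\subsection{Heights and the generic multiplicity}

Now let $F$ be $p$-adic, and let $\fs$ be the Bernstein component containing the $Y_z$. Fix a $W$-invariant Euclidean norm on the space of real unramified characters of the maximal split torus. For an irreducible representation $\sigma$ of a Levi subgroup, let $e(\sigma)$ be the norm of the real exponent of its cuspidal support.

\begin{defn}
The \emph{height} of a standard module $I_{P''}(\tau'',\nu'')$, and of its Langlands quotient, is $e(\tau'')$.
\end{defn}

Note that $e(\tau'')$ is unchanged by unitary twists and by passing to summands of unitary inductions.

\begin{lemma}\label{lem height}
Only finitely many heights occur in $\fs$. Every constituent of a standard module other than its Langlands quotient has strictly larger height.
\end{lemma}

\begin{proof}
A Bernstein component of a Levi subgroup contains finitely many discrete series up to unramified twist (\cite[Th\'eor\`eme VIII.1.2]{Wal03}). This gives the first assertion.

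The central character of $\tau''$ is unitary, so its cuspidal exponent is orthogonal to $\nu''$. Thus the Langlands quotient $J$ satisfies
\[e(J)^2=e(\tau'')^2+\|\nu''\|^2 .\]
The other constituents have the same cuspidal support as $J$. Their Langlands exponents are strictly smaller than $\nu''$ in the dominance order (\cite[XI.2.13]{BW00}), and so they have strictly smaller norm.
\end{proof}

Put $h_0=e(\tau')$. The standard modules form a basis of the Grothendieck group. Define a linear form $\mu$ on this group by
\[\mu(I)=\begin{cases}1&\text{if $I$ is generic, lies in $\fs$, and has height $h_0$},\\0&\text{for all other standard modules $I$.}\end{cases}\]

The next lemma is a form of the abstract Selberg principle (\cite{BB92}; compare the rigid cocenter of \cite{CH17}).

\begin{lemma}\label{lem compact}
There are finitely many compact open subgroups $K_j$, irreducible smooth representations $\kappa_j$ of $K_j$, and constants $a_j$, such that
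\[\mu(\Pi)=\sum_ja_j\dim\Hom_{K_j}(\kappa_j,\Pi)\]
for every representation $\Pi$ of finite length.
\end{lemma}

\begin{proof}
Let $\tau''$ be irreducible and tempered, and let $\nu''$ be an arbitrary complex parameter. In the Grothendieck group, $I_{P''}(\tau'',\nu'')$ is a sum of standard modules of height $e(\tau'')$. The dimension of its space of Whittaker functionals is at most one and does not depend on $\nu''$ (\cite{Rod73}). Hence $\mu(I_{P''}(\tau'',\nu''))$ does not depend on $\nu''$. By the Langlands classification, the same is true of $\mu(I_{P''}(\sigma,\nu''))$ for any irreducible $\sigma$.

The trace Paley--Wiener theorem (\cite{BDK86}) now gives $\phi\in C_c^\infty(G)$ with $\mu(\Pi)=\tr\Pi(\phi)$. Let $\phi_{P''}$ be the constant term of $\phi$ along $P''=M''N''$. Its traces are invariant under unramified twists. Averaging over unitary twists shows that $\phi_{P''}$ has the same traces as its restriction to $\ker H_{M''}$. By Kazhdan's density theorem (\cite{Kaz86}), its orbital integrals vanish outside $\ker H_{M''}$.

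A regular semisimple element $\gamma$ is elliptic in some Levi subgroup $M''$, and it is compact if and only if $H_{M''}(\gamma)=0$. By descent, the orbital integrals of $\phi$ vanish at all non-compact regular $\gamma$. The set of compact elements is open, closed and invariant under conjugation. So we may replace $\phi$ by its restriction to this set, without changing its traces.

Then $\phi$ is a finite sum of functions $\phi'$, each supported in a compact open subgroup $K'$. For such a function,
\[\tr\Pi(\phi')=\sum_\kappa\tr\kappa(\phi')\dim\Hom_{K'}(\kappa,\Pi),\]
and only finitely many $\tr\kappa(\phi')$ are non-zero.
\end{proof}

\subsection{Crossing reducibility points}

For a Hermitian form with $p$ positive and $p'$ negative squares, put $\mathrm{sig}=p-p'$.

\begin{defn}
For an invariant Hermitian form $B$ on a representation $\Pi$ of finite length, put
\[\mu(\Pi,B)=\sum_ja_j\,\mathrm{sig}\big(B|\Hom_{K_j}(\kappa_j,\Pi)\big).\]
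\end{defn}

This number does not change on dividing by the radical of $B$. It equals $\pm\mu(\Pi)$ when $\pm B$ is positive definite. We recall two facts from Vogan's theory of signatures (\cite[\S3]{Vog84}; see \cite{BM89} for $p$-adic groups). Both are linear algebra on the spaces $\Hom_{K_j}(\kappa_j,\Pi)$.
\begin{enumerate}
\item[(S1)] If $B$ is non-degenerate, then $\mu(\Pi,B)$ is a sum of terms $\mu(J,B_J)$, where $J$ is an irreducible constituent of $\Pi$ and $B_J$ is an invariant form on $J$. Indeed, an irreducible submodule $J$ either splits off orthogonally or is isotropic. In the second case, one passes to $J^\perp/J$.
\item[(S2)] Let $B_z$ be an analytic family of invariant forms on an analytic family $\Pi_z$ of induced representations, non-degenerate for general $z$. The layers $\Pi^n$ of the Jantzen filtration at $z_0$ carry non-degenerate invariant forms $B^n$, and $\Pi^0=\Pi_{z_0}/\mathrm{rad}(B_{z_0})$. For small $\epsilon>0$,
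\[\mu(\Pi_{z_0\pm\epsilon},B_{z_0\pm\epsilon})=\sum_{n\geq0}(\pm1)^n\mu(\Pi^n,B^n).\]
\end{enumerate}

\begin{lemma}\label{lem higher}
Let $J$ be an irreducible representation in $\fs$ of height $h>h_0$. Then $\mu(J)=0$, and $\mu(J,B)=0$ for every invariant Hermitian form $B$ on $J$.
\end{lemma}

\begin{proof}
We use descending induction on $h$, which Lemma \ref{lem height} allows. In the Grothendieck group, $J$ equals its standard module minus constituents of larger height. So $\mu(J)=0$. If $J$ is tempered and $B\neq0$, then $B$ is definite, and $\mu(J,B)=\pm\mu(J)=0$.

Suppose that $J$ is the Langlands quotient of $I_{P''}(\tau'',\nu'')$ with $\nu''\neq0$, and that $B\neq0$. Since $J$ is Hermitian, some Weyl group element preserves $\tau''$ and negates $\nu''$. The corresponding intertwining integral, times a constant, defines invariant Hermitian forms $B'_z$ on $\Pi_z=I_{P''}(\tau'',z\nu'')$. These are analytic and non-zero for $z>0$, meromorphic at $z=0$, and non-degenerate for general $z$. We choose the constant so that $B'_1$ induces $B$.

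At any $z_0>0$, the layer $\Pi^0$ is the Langlands quotient. The other layers have constituents of height larger than $h$. By (S1) and induction, they contribute zero to (S2). Thus $\mu(\Pi_z,B'_z)$ is constant for $z>0$, and it equals $\mu(J,B)$.

Finally, multiply $B'_z$ by a power of $z$ and apply (S2) at $z_0=0$. All constituents of $\Pi_0$ are tempered of height $h$, and this case was treated above. So the constant is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm deformation} for $p$-adic $F$]
The representation $Y_0$ is an orthogonal sum, for $B_0$, of irreducible tempered representations of height $h_0$. Exactly one of them is generic. By (b), $\mu(Y_0,B_0)=1$, and this value persists for small $z>0$.

By (a), at each $z_0\in(0,1]$ the layer of degree zero is the Langlands quotient. By Lemmas \ref{lem height} and \ref{lem higher} and (S1), the other layers contribute zero to (S2). Therefore $\mu(Y_1,B_1)=1$.

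Let $J$ be the Langlands quotient of $Y_1$. The same two lemmas give $\mu(J)=\mu(Y_1)=1$. If $B_1$ took no positive value, it would induce a negative definite form on $J$. We would then have $\mu(Y_1,B_1)=-\mu(J)=-1$, a contradiction.
\end{proof}

\section{Positivity of residues}\label{sec residues}

We return to the global setting of \S\ref{sub Eisenstein}.

\begin{thm}\label{thm residues}
Suppose that $c(s)$ has a pole at a real point $s_0>0$. Then the pole is simple and its residue is positive. Moreover, $I(\pi_v,s_0)$ has an irreducible unitary quotient for every place $v$.
\end{thm}

\begin{proof}
For $v\in S$, take the family $f_{v,s}$ of Corollary \ref{cor local sign}. For $v\notin S$, take $f_v^0$. Let $f_s$ be their tensor product. By \eqref{eq factorization},
\[\langle M(s)f_s,f_{\bar s}\rangle=c(s)\,b(s),\]
where $b$ is holomorphic near $s_0$ and $b(s_0)>0$. By (E1), the left side has at most a simple pole at $s_0$, with non-negative residue. This proves the first assertion.

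It also shows that $M(s)$ has a pole at $s_0$. The residues of the Eisenstein series then form a non-zero unitary quotient of $I(\pi,s_0)$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor tempered}]
By temperedness, each $L(s,\pi,r_i)$ is finite and non-zero for $s>1$, and hence positive there. Apply \eqref{eq FE} to the numerators of $c(s)$ with $i\geq2$. Near $s=\half$ we get
\[c(s)=b(s)\,L(1-s,\pi,r_1)\,L(2s,\pi,r_2)\prod_{i\geq2}\varepsilon(\half,\pi,r_i),\]
with $b$ holomorphic and $b(\half)>0$. The factor $L(2s,\pi,r_2)$ has a pole at $s=\half$, with positive leading coefficient. Now apply Theorem \ref{thm residues} at $s_0=\half$.
\end{proof}

\section{The value at $s=3/2$}\label{sec 32}

In this section, we are in the setting of \S\ref{sub Heisenberg}, and we assume \eqref{eq central}. We abbreviate $L(s)=L(s,\pi,r)$. Our goal is the following.

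\begin{thm}\label{thm 32}
The function $L(s)$ is finite and positive on $[\frac32,\infty)$.
\end{thm}

\subsection{Non-unitarity and poles}

The argument in this subsection is in the spirit of the Casimir inequality for Hecke algebras (\cite{BCT12}). We begin with an estimate in the Weyl group. Put
\[Z=\sum_{\beta>0,\ (\beta,\theta)>0}s_\beta\ \in\ \BC[W].\]

\begin{lemma}\label{lem Weyl}
Let $x$ be a $W_M$-fixed unit vector in a unitary representation of $W$. Then $\langle Zx,x\rangle\geq-3$.
\end{lemma}

\begin{proof}
The group $W$ is transitive on the roots, and $W_M$ is the stabilizer of $\theta$. So we may define $x_\beta=yx$ for $\beta=y\theta$. Put
\[A_j=\sum_{(\beta,\theta)=j}\langle x_\beta,x\rangle .\]
These numbers are real, and $A_2=1$. We have $s_\theta\theta=-\theta$. The map $\beta\mapsto s_\beta\theta=\theta-\beta$ permutes the roots with $(\beta,\theta)=1$. Hence $\langle Zx,x\rangle=A_1+A_{-2}$.

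The kernels $(\beta,\gamma)$, $(\beta,\gamma)^2$ and $\langle x_\beta,x_\gamma\rangle$ on the set of roots are positive semi-definite and $W$-invariant. By Schur's product theorem,
\[\sum_{\beta,\gamma}\big((\beta,\gamma)+(\beta,\gamma)^2\big)\langle x_\beta,x_\gamma\rangle\geq0 .\]
Dividing by the number of roots gives $6+2A_1+2A_{-2}\geq0$.
\end{proof}

\begin{prop}\label{prop non-unitary}
Let $F$ be $p$-adic. Let $\pi$ be an irreducible unramified generic unitary representation of $M(F)$ satisfying \eqref{eq central}. If $s>1$, then $I(\pi,s)$ has no irreducible unitary quotient.
\end{prop}

\begin{proof}
Let $q$ be the order of the residue field, $\varpi$ a uniformizer, and $\mathcal I$ the standard Iwahori subgroup. For $y$ in the affine Weyl group, let $T_y$ be the characteristic function of $\mathcal Iy\mathcal I$ multiplied by $q^{-l(y)/2}$, where $\mathcal I$ has volume one. For a simple reflection, this element has eigenvalues $q^{1/2}$ and $-q^{-1/2}$.

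Let $J$ be an irreducible unitary quotient of $I(\pi,s)$. Let $V\subseteq J^{\mathcal I}$ be the subspace on which all simple reflections of $W_M$ act by $-q^{-1/2}$. Put $t=\theta^\vee(\varpi)$, and let $s_{\mathrm{aff}}$ be the affine simple reflection. Then $t$ is the product of $s_{\mathrm{aff}}$ and $s_\theta$, in some order, and the lengths add. So $T_t$ is the product of $T_{s_{\mathrm{aff}}}$ and $T_{s_\theta}$. These two operators are self-adjoint. They commute with the Hecke algebra of $W_M$, and thus preserve $V$.

We claim that $T_t$ has the eigenvalue $q^{2s}$ on $V$. Taking Hermitian duals embeds $J$ in $I(\pi,-s)$. So the normalized Jacquet module $r_P(J)$ maps onto $\pi\otimes|\theta|^{-s}$. By \eqref{eq central}, $t$ acts on this quotient by $q^{2s}$. The natural map $J^{\mathcal I}\to r_P(J)^{\mathcal I\cap M}$ is an isomorphism. It respects the Hecke algebra of $W_M$ and carries $T_t$ to the action of $t$ (\cite{Cas80}).

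Since $\pi$ is unramified and generic, it is a full principal series (\cite{BM94, Li92}). Thus $\pi^{\mathcal I\cap M}$ is the regular representation of the Hecke algebra of $W_M$, and it contains the sign character. This proves the claim. Consequently,
\begin{equation}\label{eq norm}
q^{2s}\leq\|T_{s_{\mathrm{aff}}}\|\cdot\|T_{s_\theta}|_V\|=\|T_{s_{\mathrm{aff}}}\|\cdot\|T_{s_\theta}^2|_V\|^{1/2},\qquad\|T_{s_{\mathrm{aff}}}\|\leq q^{1/2}.
\end{equation}

Now $w_0=s_\theta w_0^M$, with lengths adding, so $T_{w_0}^2=T_{s_\theta}^2T_{w_0^M}^2$. The element $T_{w_0}^2$ is central in the finite Hecke algebra. On the simple module corresponding to an irreducible representation $\sigma$ of $W$, it acts by $q^{n(\sigma)}$. Here $n(\sigma)$ is the scalar by which $\sum_{\beta>0}s_\beta$ acts on $\sigma$ (\cite[Theorem 9.2.2]{GP00}). On $V$, the element $T_{w_0^M}^2$ acts by $q^{-N_M}$, where $N_M$ is the number of positive roots of $M$.

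Hence each eigenvalue of $T_{s_\theta}^2$ on $V$ is $q^{n(\sigma)+N_M}$ for some $\sigma$ which contains the sign character of $W_M$. Let $x$ be a $W_M$-fixed unit vector in $\sigma\otimes\mathrm{sgn}$. Then $-n(\sigma)=N_M+\langle Zx,x\rangle$. By Lemma \ref{lem Weyl}, $n(\sigma)+N_M\leq3$. So \eqref{eq norm} gives $q^{2s}\leq q^{1/2}q^{3/2}$, that is, $s\leq1$.
\end{proof}

\begin{cor}\label{cor no poles}
The complete function $L(s)$ has no pole on $(1,\infty)$.
\end{cor}

\begin{proof}
Otherwise, let $s_0>1$ be the largest real pole. Then $L(1+s_0)$ is finite and $\xi(1-2s_0)\neq0$. By \eqref{eq FE} and \eqref{eq c Heisenberg}, $c(s)$ has a pole at $s_0$. Theorem \ref{thm residues} then contradicts Proposition \ref{prop non-unitary} at any place $v\notin S$.
\end{proof}

\subsection{A mean value estimate and zeros}

The following lemma is a variant of a classical mean value argument for Dirichlet series (see \cite[Chapter IX]{Tit39}).

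\begin{lemma}\label{lem Dirichlet}
Let $g(s)=\sum b_nn^{-s}$ converge absolutely for $\Rea s\geq A$, where $A>1$. Suppose that, for every $\epsilon>0$, it continues holomorphically to the region where $\Rea s\geq1+\epsilon$ and $\Ima s$ is large, and is $O_\epsilon(\log\Ima s)$ there. Then the series converges absolutely for $\Rea s>\frac32$.
\end{lemma}

\begin{proof}
Fix $\phi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$, with Mellin transform $\widetilde\phi$. Let $X$ be large and $T=X^2$. For $T\leq t\leq2T$, put
\[D(t)=\sum_nb_nn^{-it}\phi(n/X)=\frac1{2\pi i}\int_{(A)}g(s+it)\widetilde\phi(s)X^s\,ds .\]
Move the part $|\Ima s|\leq T/2$ of the contour to $\Rea s=1+\epsilon$. The other pieces are negligible, by the rapid decay of $\widetilde\phi$. Thus $D(t)\ll X^{1+2\epsilon}$. The mean value theorem for Dirichlet polynomials (\cite{MV74}) gives
\[\sum_{X\leq n\leq2X}|b_n|^2\ll\frac1T\int_T^{2T}|D(t)|^2dt\ll X^{2+4\epsilon}.\]
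By the Cauchy--Schwarz inequality, $\sum_{X\leq n\leq2X}|b_n|\ll X^{3/2+2\epsilon}$.
\end{proof}

\begin{prop}\label{prop zero free}
The partial $L$-function $L^S(s)$ has no zeros or poles in $\Rea s>\frac32$.
\end{prop}

\begin{proof}
Choose $A>1$ so that the Euler product and its logarithmic derivative converge absolutely for $\Rea s\geq A$. Write $t=\Ima s$.

We first bound $L^S(s)$, using the boundedness of $M(s)$ as in \cite{GS01}. At a finite place $v\in S$, take a section supported on the open Bruhat cell. It can be chosen entire, periodic in $s$, and of fixed level, so that $(A_v(s)f_{v,s})(1)$ is a non-zero constant vector. At an Archimedean place, take a non-zero $K$-finite matrix coefficient of $A_v(s)$. It is a rational function times a ratio of shifted gamma factors (\cite[Theorem 2.1]{Art89}). By Stirling's formula, it is bounded below by a power of $t$ in vertical strips, for large $t$.

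Now (E1), (E2) and (E3) show that
\[\frac{L^S(s)\,\zeta^S(2s)}{L^S(1+s)\,\zeta^S(1+2s)}\]
is holomorphic and polynomially bounded for $1\leq\Rea s\leq A$ and large $t$. The zeta factors are bounded above and below there. Descending from $\Rea s\geq A$ in steps of one, we find that $L^S(s)$ is holomorphic and polynomially bounded for $\Rea s\geq1$ and large $t$.

Next, let $\Rea s>0$ and $t\neq0$. Choose $f_v$ with $\lambda_{v,s}(f_v)\neq0$ for $v\in S$. By (E1), $W(f,\cdot)$ is holomorphic at $s$. So (E3) gives $L^S(1+s)\neq0$.

Apply the Borel--Carath\'eodory inequality to $\log L^S$ on discs centered at $A+it$. It gives $(L^S)'/L^S\ll_\epsilon\log t$ for $\Rea s\geq1+\epsilon$ and large $t$. By Lemma \ref{lem Dirichlet}, this logarithmic derivative is holomorphic in the whole half-plane $\Rea s>\frac32$.
\end{proof}

It remains to treat the endpoint.

\begin{lemma}\label{lem endpoint}
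The function $L^S(s)$ does not vanish at $s=\frac32$.
\end{lemma}

\begin{proof}
Suppose that it does. By (E3), there is $f=\otimes f_v$, spherical outside $S$, such that $W(f,s)$ has a pole at $s=\half$. By (E1), the pole is simple, and its residue is the Whittaker coefficient of $\Res_{1/2}E(f,s)$.

Fix $v\notin S$ and let $f_v$ vary. The residues form a unitary, hence semisimple, quotient $U$ of $I(\pi_v,\half)$. It carries a Whittaker functional which is non-zero on the spherical vector. At most one irreducible summand of $U$ is generic, so one summand is both generic and spherical.

Such a representation is a full unramified principal series, and its inducing character $\eta$ satisfies $\eta(\beta^\vee(\varpi))\neq q^{\pm1}$ for all roots $\beta$ (\cite{BM94, Li92}). But by \eqref{eq central}, $I(\pi_v,\half)$ is a principal series with $\eta(\theta^\vee(\varpi))=q^{-1}$. This is a contradiction.
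\end{proof}

\begin{proof}[Proof of Theorem \ref{thm 32}]
The local factors have no zeros. So Proposition \ref{prop zero free} and Lemma \ref{lem endpoint} show that $L(s)$ has no zero on $[\frac32,\infty)$. By Corollary \ref{cor no poles}, it has no pole there. It is real on this half-line and positive for large $s$, so it is positive throughout.
\end{proof}

\section{Proof of the main theorem}\label{sec proof}

\begin{thm}\label{thm main}
Let $G$ be a split reductive group over $k$ of type $E_6$, $E_7$ or $E_8$, with connected center. Let $P=MN$ be its Heisenberg parabolic subgroup. Let $\pi$ be a globally generic unitary cuspidal representation of $M(\A)$ with $\omega_\pi\circ\theta^\vee=1$. Then $L(s,\pi,r)$ is holomorphic at $s=\half$, and
\[L(\half,\pi,r)\geq0 .\]
\end{thm}

\begin{proof}
The function $\xi$ has a simple pole at $0$ with negative residue. So $\xi(1-2s)$ has a simple pole at $s=\half$ with positive residue. We have $\xi(2)>0$, and $0<L(\frac32,\pi,r)<\infty$ by Theorem \ref{thm 32}. Thus \eqref{eq c Heisenberg} reads
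\[c(s)=\frac{b(s)\,L(1-s,\pi,r)}{s-\half},\]
with $b$ holomorphic near $\half$ and $b(\half)>0$.

By Theorem \ref{thm residues}, $c(s)$ has at most a simple pole at $s=\half$. Hence $L(s,\pi,r)$ is holomorphic there. If $L(\half,\pi,r)\neq0$, then $c(s)$ does have a pole, and its residue $b(\half)L(\half,\pi,r)$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm intro}]
Take $G$ adjoint. The center of $M$ is then $\theta^\vee(\mathbb G_m)$. For $G$ of type $E_6$, $E_7$, $E_8$, the quotient of $M$ by its center is $\PGL_6$, $\PGSO_{12}$, $E_7^{\mathrm{ad}}$, respectively. The restriction of $r$ to the dual group of this quotient is the representation in \eqref{eq three cases}. A globally generic cuspidal representation of the quotient inflates to one of $M(\A)$ satisfying \eqref{eq central}, so Theorem \ref{thm main} applies. The two half-spin representations are interchanged by an outer automorphism, so both are covered.
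\end{proof}

\begin{proof}[Proof of Corollary \ref{cor GL6}]
The Heisenberg Levi subgroup of the simply connected group $E_6^{\mathrm{sc}}$ is
\[\{(g,a)\in\GL_6\times\GL_1\mid\det g=a^3\}.\]
Take $G=(E_6^{\mathrm{sc}}\times\GL_1)/\mu_3$, which has connected center. The map $((g,a),z)\mapsto(gz,az^3)$ identifies $M$ with $\GL_6\times\GL_1$. Under this identification, $r=\wedge^3\otimes\mathrm{id}$ and $\theta^\vee(z)=(z,z^2)$. The representation $\pi\boxtimes\chi$ is unitary, cuspidal and globally generic, and \eqref{eq central} is the condition $\omega_\pi\chi^2=1$. The corollary now follows from Theorem \ref{thm main}.
\end{proof}

\end{document}
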